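\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\swapnumbers
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{cor}[subsection]{Corollary}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{propos}[subsection]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[subsection]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\one}{\mathbf 1}
\newcommand{\bl}{\boldsymbol\lambda}
\newcommand{\Ccal}{\mathcal C}
\newcommand{\vare}{\varepsilon}
\newcommand{\lmin}{\lambda_{\min}}
\newcommand{\lmax}{\lambda_{\max}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Leb}{Leb}

\title[Sharp projection theorems with expansion]{Sharp Projection Theorems with Expansion in Arbitrary Representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

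\begin{document}

\begin{abstract}
We find the optimal rate at which expanding translates of a unipotent group spread out a Frostman measure, in every finite dimensional real representation. The rate is the one dictated by invariant linear subspaces.

As a consequence, the associated families of projections satisfy Marstrand's theorem as soon as they satisfy it for linear subspaces. The proof uses neither decoupling nor sum-product estimates.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $a_t$ be a diagonal flow on a vector space, and let $U$ be a unipotent group which it expands. If $\mu$ is a measure of dimension $\alpha$ and $u\in U$ is typical, how much of $\mu$ can $a_tu$ send into one ball? The preimage of a ball is a box whose axes range over a thin family of flags, so this is a restricted projection problem, posed at several scales at once. Estimates of this kind supply the gain of dimension in recent proofs of effective equidistribution for unipotent flows~\cite{LMW,LMWY,Lin}.

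The best understood case is that of an irreducible representation of $\SL_2(\R)$, where the flags osculate the moment curve. The corresponding projections satisfy Marstrand's theorem. This was proved for projections of $\R^3$ to lines in~\cite{KOV,PYZ}, and in general by Gan, Guo, and Wang~\cite{GGW} by means of decoupling~\cite{BDG}. Lin and Ohm~\cite{LO} derived from it an explicit exponential saving for the mass of boxes, see also~\cite{LMWY}.

For larger groups this route is closed, because Marstrand's theorem can fail. Lin~\cite{Lin} observed that it already fails for $\mathrm{SO}(2,2)$ acting on $\mathfrak{sl}_2\otimes\mathfrak{sl}_2$. The known substitutes, due to B\'enard and He~\cite{BH}, Lin~\cite{Lin}, and Lindenstrauss, Mohammadi, and Yang~\cite{LMY}, descend from Bourgain's sum-product and projection theorems~\cite{Bou}. They give a small unspecified saving, under additional hypotheses.

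In this paper we determine the exact saving in all cases.

Let $V=\bigoplus_{\lambda\in\Sigma}V_\lambda$ be an orthogonal decomposition of an $n$-dimensional Euclidean space, indexed by a finite set $\Sigma\subset\R$ of \emph{weights} with extreme elements $\lmin$ and $\lmax$. Let $a_t$ act on $V_\lambda$ by $e^{\lambda t}$. Let $U\subset\mathrm{GL}(V)$ be a connected unipotent group normalized by $a_t$, with $a_{-t}ua_t\to1$ as $t\to+\infty$ for all $u\in U$. Let $m$ be the normalized restriction of Haar measure to a bounded open subset of $U$.

A \emph{submodule} is a subspace $W$ invariant under $a_t$ and $U$. We put $W_\lambda=W\cap V_\lambda$ and $\tr W=\sum\lambda\dim W_\lambda$. For an integer $0\le k<n$ and $\alpha\in[k,k+1]$, define
\begin{equation}\label{eq:Theta}
\Theta_V(\alpha)=\min_{W\subset W'}\bigl((k+1-\alpha)\tr W+(\alpha-k)\tr W'\bigr),
\end{equation}
where $W\subset W'$ run over submodules of dimensions $k$ and $k+1$. In particular, $\Theta_V(k)$ is the least trace of a $k$-dimensional submodule.

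Our main result is the following.

\begin{thm}\label{thm:main}
Let $\alpha\in[0,n]$ and $\vare>0$. There exist $\eta>0$ and $t_0$ with the following property. Let $t\ge t_0$, let $\delta,C>0$, and let $\mu$ be a Borel probability measure on $V$ with
\[
\mu(B(x,r))\le Cr^\alpha\qquad\text{for all $x\in V$ and $e^{-\lmax t}\delta\le r\le e^{-\lmin t}\delta$.}
\]
Then for all $u$ outside a set of $m$-measure at most $e^{-\eta t}$, there is $F_u\subset V$ with $\mu(V\setminus F_u)\le e^{-\eta t}$ such that for all $x\in F_u$,
\[
\mu\bigl(\{x':\|a_tux'-a_tux\|\le\delta\}\bigr)\le Ce^{-(\Theta_V(\alpha)-\vare)t}\delta^\alpha .
\]
For every $V$ and $\alpha$, this statement is false if $\Theta_V(\alpha)$ is replaced by a larger number.
\end{thm}

\begin{remark}
For the irreducible representation of $\SL_2(\R)$ of dimension $n$, with consecutive weights differing by $1$, the function $\Theta_V$ interpolates linearly between the values $\Theta_V(k)=k(n-k)/2$. The exponent of~\cite{LO} agrees with this at integers, and is smaller at all other $\alpha\in(1,n-1)$.

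In Lin's example, with weights $2,1,1,0,0,0,-1,-1,-2$, the function $\Theta_V$ interpolates linearly between the values
\[
0,\ 2,\ 3,\ 3,\ 4,\ 4,\ 3,\ 3,\ 2,\ 0\qquad\text{at }\alpha=0,1,\ldots,9.
\]
Thus the optimal exponent need not be concave.
\end{remark}

In the setting of homogeneous dynamics, one can say exactly when there is a saving.

\begin{cor}\label{cor:semisimple}
Let $H$ be a connected semisimple linear Lie group without compact factors. Let $a_t$ be an $\R$-diagonalizable one parameter subgroup which projects nontrivially to every simple factor, and let $U$ be its expanding horospherical subgroup. Let $V$ be a representation of $H$ with no nonzero fixed vector. Then $\Theta_V(\alpha)\ge0$, with equality if and only if $\alpha$ is the dimension of an $H$-invariant subspace.
\end{cor}

For irreducible $V$ we thus gain at every $\alpha\in(0,n)$. In~\cite{Lin} a gain is obtained under the assumption that the $H$-orbit of the space of $U$-fixed vectors lies in no proper Schubert variety. No such assumption is needed here.

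We next turn to projections in the usual sense. Given $c\in\R$, put
\[
V_+=\bigoplus_{\lambda>c}V_\lambda,\qquad V_-=\bigoplus_{\lambda\le c}V_\lambda,
\]
and write $x=x_++x_-$ accordingly. Note that $V_+$ is a submodule.

\begin{thm}\label{thm:proj}
Let $k=\dim V_+\ge 1$ and $\pi_u(x)=(ux)_+$. The following are equivalent.
\begin{enumerate}
\item For every subspace $W$ of dimension $k$, there is $u\in U$ with $\pi_u(W)=V_+$.
\item The only submodule of dimension $k$ is $V_+$.
\item For every Borel set $F\subset V$, we have $\dim\pi_u(F)=\min(\dim F,k)$ for almost every $u\in U$, where $\dim$ is Hausdorff dimension.
\end{enumerate}
\end{thm}

Du~\cite{Du} conjectured, for curves in a Grassmannian, that any failure of Marstrand's theorem is witnessed by a linear subspace. Lin~\cite{Lin} asked for an optimal projection theorem under a hypothesis like~(1). Theorem~\ref{thm:proj} establishes this principle for all the families $\{\pi_u\}$. It contains the moment curve case of the projection theorem in~\cite{GGW}. Other sharp results governed by linear subspaces are those of Zahl~\cite{Zahl} and Gan~\cite{Gan} on unions of lines and planes. See also~\cite{OS,CSWZ} for measures on Grassmannians which avoid pencils at most scales.

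Let us describe the proof. We record the masses of boxes of all shapes in a function, the \emph{profile}. This is a version in several variables of the usual branching function, and it is submodular, a property of boxes which is also central in~\cite{BH}. We take a profile with the worst rate, blow it up, and average over magnifications, in the spirit of Furstenberg~\cite{Fur}. Submodularity then forces the measure to resemble a product with respect to $V_+\oplus u^{-1}V_-$, for some $c$ and many $u$ at once. Product structure is also extracted from extremal configurations by Orponen and Shmerkin~\cite{OS}, who combine it with additive combinatorics.

Here we argue differently. Such a product is either confined to a submodule, or is a superposition of polynomial curves. Under the flow these curves line up with a $U$-fixed vector, as in Ratner's shearing argument~\cite{Rat}. We divide by this vector and use induction on $\dim V$.

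The proof uses compactness, and gives no explicit value of $\eta$. We also do not determine the almost sure lower bound for $\dim\pi_u(F)$ when the conditions of Theorem~\ref{thm:proj} fail.

\subsection{Constants and asymptotic notation}
We write $A\ll B$ if $A/B$ is bounded by a constant depending only on the fixed data, and $A\asymp B$ if $A\ll B\ll A$. In Sections~\ref{sec:main} and~\ref{sec:key} most objects depend on a parameter $N\to\infty$, which we suppress. There $A\lessapprox B$ means $A\le e^{o(N)}B$, and $A\approx B$ means $A\lessapprox B\lessapprox A$. A quantity is \emph{negligible} if it is $O(e^{-RN})$ for every $R$.

For $v\in\R^\Sigma$ we write $\|v\|=\max|v_\lambda|$. Inequalities between vectors, and the operations $\vee$ and $\wedge$, are coordinatewise. We put $\one=(1)_{\lambda\in\Sigma}$ and $\bl=(\lambda)_{\lambda\in\Sigma}$. Once $c$ is given, we write $v=v_++v_-$, with $v_+$ supported on $\lambda>c$ and $v_-$ on $\lambda\le c$.

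\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

We first enlarge the setting, to make it stable under perturbation. Choose a basis $(X_j)$ of $\mathrm{Lie}(U)$ with $X_jV_\lambda\subset V_{\lambda+\beta_j}$, where $\beta_j>0$. By a \emph{module} we mean any Euclidean space of dimension at most $n$, orthogonally graded by $\Sigma$, with operators $X_j$ which raise weights by $\beta_j$. Some summands may vanish, and no relations among the $X_j$ are imposed. Submodules, quotients, and $\Theta_V$ make sense for any module $V$. We let $I=[\lmin,\lmax]$ be the convex hull of the weights which occur in $V$.

Consider the free $n$-step nilpotent Lie algebra on generators of weights $\beta_j$. Its simply connected group acts polynomially on every module, and has dilations which we write as $u\mapsto a_tua_{-t}$. Let $\Omega$ be the cube $[-1,1]\times\cdots\times[-1,1]$ in exponential coordinates on this group, with respect to a homogeneous basis. From now on, $m$ is the normalized Lebesgue measure on $\Omega$. This loses nothing: a bounded subset of $U$ is covered by finitely many right translates of the image of a smaller cube, and a right translation can be absorbed into $\mu$.

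An inequality $A\lessapprox B$ between random quantities holds \emph{typically} if, for each $\eta>0$, the probability that $A>e^{\eta N}B$ decays exponentially in $N$. Most of our typical inequalities come from Markov's inequality and the next lemma.

\begin{lemma}\label{lem:markov}
Let $B,B'$ be symmetric convex bodies, with $B'$ covered by $K$ translates of $\frac12B$. For finite measures $\mu,\nu$ on $V$,
\[
\int\frac{\nu(x+B')}{\mu(x+B)}\,d\mu(x)\le K\nu(V).
\]
Hence, if $x$ has law $\mu$, the following hold typically.
\begin{enumerate}
\item[(a)] $\mu(x+B')\lessapprox K\mu(x+B)$.
\item[(b)] $\mu(Z(x)\cap(x+B))\approx\mu(x+B)$. Here $Z(x)$ is the atom of $x$ in any countable partition such that each translate of $B$ meets $O(1)$ atoms.
\end{enumerate}
\end{lemma}

\begin{proof}
The $\mu$-integral of $1/\mu(x+B)$ over a translate of $\frac12B$ is at most $1$. Its integral over any translate of $B'$ is therefore at most $K$, and Fubini's theorem gives the inequality. For (a) take $\nu=\mu$. For (b) apply the inequality to $\mu|_Z$ and $\mu|_{Z+B}$, and sum over the atoms $Z$.
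\end{proof}

A \emph{system} over a module $V$ is a sequence of reals $N\to\infty$, together with the following data for each $N$:
\begin{itemize}
\item a module structure on the graded space $V$, converging to the given one;
\item a probability measure $\mu$ on $V$;
\item a set $E\subset V\times\Omega$ with $(\mu\times m)(E)\approx1$.
\end{itemize}
In a system, $u$ always acts through the $N$-th structure. To \emph{refine} a system is to pass to a subsequence and to subsets of $E$ which still have measure $\approx1$. By a diagonal argument, countably many typical inequalities can be made to hold uniformly on $E$, by discarding a proportion $o(1)$ of it. We do this without further mention.

For $v\in\R^\Sigma$, let $B_v=\{x:\|x_\lambda\|\le e^{-Nv_\lambda}\text{ for all }\lambda\}$. A system has \emph{profile} $h:\R^\Sigma\to\R$ if, for every $v$,
\begin{equation}\label{eq:profile}
\mu(x+u^{-1}B_v)\approx e^{-Nh(v)}\mu(x+u^{-1}B_0)\qquad\text{uniformly for }(x,u)\in E.
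\end{equation}
Let $\Ccal(V)$ be the set of profiles of systems over $V$. If $\mu$ is the image of a measure on another space, we may let $E$ be an event in the product of that space with $\Omega$. This gives no new profiles, since~\eqref{eq:profile} involves only $(x,u)$. We write $T_ph=h(p+\cdot)-h(p)$.

\begin{lemma}\label{lem:profiles}
Every system has a refinement with a profile. Moreover:
\begin{enumerate}
\item Each $h\in\Ccal(V)$ has $h(0)=0$, is nondecreasing and $(\dim V_\lambda)$-Lipschitz in each $v_\lambda$, and is submodular:
\[
h(v)+h(v')\ge h(v\vee v')+h(v\wedge v').
\]
\item The set $\Ccal(V)$ is compact for locally uniform convergence. It is stable under the rescalings $h\mapsto r^{-1}h(r\,\cdot)$, $r>0$, and under $T_p$ for $p=s\one+t\bl$ with $s\in\R$ and $t\ge0$.
\item For $h\in\Ccal(V)$, $c\in\R$, and $R>0$, there is $h'\in\Ccal(V_+)$ such that
\[
h'(v)=h(v_++R\one_-)-h(R\one_-)\qquad\text{for }\|v\|\le R.
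\]
\end{enumerate}
\end{lemma}

\begin{proof}
The mass on the left of~\eqref{eq:profile} is monotone in $v$. By Lemma~\ref{lem:markov}(a), its logarithm divided by $N$ satisfies the stated Lipschitz bounds at rational $v$, up to $o(1)$. We pigeonhole the normalized logarithms of the ratios in~\eqref{eq:profile} for the first $k$ rational vectors, to precision $1/k$. Letting $k$ grow slowly and passing to a subsequence gives~\eqref{eq:profile} for rational $v$. By monotonicity it then holds for all $v$, locally uniformly.

For fixed $u$, consider the dyadic grid with sides $\asymp e^{-Nv_\lambda}$ along $V_\lambda$. Let $Z_v$ be the atom of $x$ in its pullback by $u$. By Lemma~\ref{lem:markov}, $\mu(Z_v)\approx\mu(x+u^{-1}B_v)$. Since $Z_{v\vee v'}=Z_v\cap Z_{v'}$, summation over atoms gives
\[
\int\frac{\mu(Z_v)\mu(Z_{v'})}{\mu(Z_{v\vee v'})\mu(Z_{v\wedge v'})}\,d\mu\le1.
\]
So the integrand is typically $\lessapprox1$, which proves (1).

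Compactness follows from (1) and a diagonal argument. Rescaling amounts to replacing $N$ by $rN$. For $T_p$, put $\Omega_t=a_{-tN}\Omega a_{tN}$, and cover $\Omega$ by $O(1/m(\Omega_t))$ translates $\Omega_tu_0$ with $u_0\in\Omega$. For one of them, $E$ has density $\approx1$ in $V\times\Omega_tu_0$. Let $g_p=e^{sN}a_{tN}$, so that $g_pB_{p+v}=B_v$. For $u=g_p^{-1}u'g_pu_0$ with $u'\in\Omega$, the map $g_pu_0$ sends $u^{-1}B_{p+v}$ to $u'^{-1}B_v$. Thus $(g_pu_0)_*\mu$ gives a system with profile $T_ph$.

For (3), partition $V$ according to the $e^{-RN}$-cube containing $x_-$. Choose an atom $Z$ over which $E$ has density $\approx1$, and push the normalized measure $\mu|_Z$ forward by $x\mapsto x_+$. For $x,x'\in Z$ we have $u(x'-x)=u(x'_+-x_+)+O(e^{-RN})$. By Lemma~\ref{lem:markov}(b), a refinement of this system has a profile of the required form.
\end{proof}

Theorem~\ref{thm:main} reduces to the following inequality.

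\begin{propos}\label{prop:main}
For every module $V\ne0$, every $\alpha\in[0,\dim V]$, and every $h\in\Ccal(V)$,
\[
h(\bl)\ge\min_{s\in I}\bigl(h(s\one)-\alpha s\bigr)+\Theta_V(\alpha).
\]
\end{propos}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By scaling, we may take $\delta=1$. By Fubini's theorem, it suffices to bound the measure of the set $E$ of pairs $(x,u)$ violating the conclusion by $e^{-2\eta t}$. If no $\eta$ and $t_0$ achieve this, we obtain a system with $N=t$. On $E$ we have
\[
\mu(x+u^{-1}B_{\bl})>Ce^{-(\Theta_V(\alpha)-\vare)N},\qquad \mu(x+u^{-1}B_{s\one})\ll Ce^{-\alpha sN}\quad(s\in I).
\]
The profile of a refinement then satisfies $h(\bl)\le h(s\one)-\alpha s+\Theta_V(\alpha)-\vare$ for all $s\in I$. This contradicts Proposition~\ref{prop:main}.

For sharpness, let $W\subset W'$ attain the minimum in~\eqref{eq:Theta}. Write $W'=W\oplus\R z$, where $z$ is a unit vector of some weight $\lambda$. Let $\mu$ be the product of the uniform measure on the unit ball of $W$ and an Ahlfors $(\alpha-k)$-regular probability measure on $[0,1]z$. Then $\mu(B(x,r))\ll r^\alpha$ for all $r$. Since $uz\in z+W$, for $|\sigma|\le e^{-\lambda t}\delta/2$ the set $\{w\in W:\|a_tu(w+\sigma z)\|\le\delta\}$ has volume $\gg e^{-t\tr W}\delta^k$. Suppose that $e^{-\lmin t}\delta$ is small. Then the mass in the theorem is $\gg e^{-\Theta_V(\alpha)t}\delta^\alpha$, for all $u$ in the support of $m$ and all $x$ in the support of $\mu$ whose $W$-component has norm at most $1/2$.
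\end{proof}

The proof of the proposition needs three properties of $\Theta_V$. Call $d\in\R^\Sigma$ \emph{admissible} if there are graded subspaces $S\subset L$ with $X_jL\subset S$ for all $j$ and
\[
\dim S_\lambda\le d_\lambda\le\dim L_\lambda\qquad\text{for all }\lambda.
\]
We write $|d|=\sum d_\lambda$.

\begin{lemma}\label{lem:Theta}
The following hold for every module $V$.
\begin{enumerate}
\item $\Theta_V(\alpha)$ is the minimum of $d\cdot\bl$ over admissible $d$ with $|d|=\alpha$.
\item For submodules $S\subset L$ and $0\le\alpha\le\dim L/S$, we have
\[
\Theta_V(\dim S+\alpha)\le\tr S+\Theta_{L/S}(\alpha).
\]
\item If $M\subset V_-$ is a submodule, then $\Theta_V(\alpha)-c\alpha$ is nonincreasing on $[0,\dim M]$.
\end{enumerate}
\end{lemma}

\begin{proof}
For a fixed pair $S\subset L$ as in the definition, the minimum in (1) is attained at a vector with at most one nonintegral coordinate, and every graded subspace between $S$ and $L$ is a submodule. Conversely, the pairs in~\eqref{eq:Theta} satisfy $X_jW'\subset W$. This gives (1). Part (2) follows by taking preimages of submodules.

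For (3), let $d$ be admissible for $S\subset L$. Choose a complete flag $0=M^0\subset M^1\subset\cdots$ of submodules of $M$, and put $d^i_\lambda=\max(d_\lambda,\dim(S+M^i)_\lambda)$. Every point of the segment from $d^i$ to $d^{i+1}$ is admissible, for the pair $S+M^i\subset L+M^{i+1}$. These segments form a path from $d$ to a vector whose coordinates sum to at least $\dim M$. Along this path only coordinates with $\lambda\le c$ change, and they increase. So the scalar product with $\bl-c\one$ does not increase, and (3) follows from (1).
\end{proof}

We prove Proposition~\ref{prop:main} by induction on $\dim V$. \emph{Until the end of Section~\ref{sec:key}, we assume it for all nonzero modules of dimension less than $\dim V$.}

Given $c$, put $b=\bl-c\one$, and let
\[
M=\{w\in V:(uw)_+=0\text{ for all }u\}
\]
be the largest submodule contained in $V_-$. We say that $h$ \emph{splits} at $c$ if
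\[
h(v)=h(v_+)+h(v_-)\qquad\text{for all }v\ge0,
\]
and that $h$ is \emph{confined} at $c$ if
\[
h(v_-)\le\sum_{\lambda\le c}v_\lambda\dim M_\lambda\qquad\text{for all }v\ge0.
\]
The next lemma is the geometric part of the argument. It is proved in Section~\ref{sec:key}.

\begin{lemma}\label{lem:key}
Suppose that $h\in\Ccal(V)$ splits at $c$ and is not confined at $c$. Then for $\alpha\in[0,\dim V]$ and all large $y$,
\[
h(yb)\ge\min_{s\in I}\bigl(h(yb-\bl+s\one)-\alpha s\bigr)+\Theta_V(\alpha).
\]
\end{lemma}

It settles the case of linear profiles at once.

\begin{lemma}\label{lem:linear}
If $h(v)=d\cdot v$ belongs to $\Ccal(V)$, then $d\cdot\bl\ge\Theta_V(|d|)$.
\end{lemma}

\begin{proof}
This profile splits at every $c$. If it is not confined at some $c$, apply Lemma~\ref{lem:key} with $\alpha=|d|$. Otherwise, taking $c=\lambda$ gives $d_\lambda\le\dim M_\lambda$, and for this $c$ the space $M_\lambda$ is killed by every $X_j$. Hence $d$ is admissible, with $S=0$ and $L=\bigcap_j\ker X_j$.
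\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:main}]
Let $\Theta^*$ be the minimum of
\[
h(\bl)-\min_{s\in I}\bigl(h(s\one)-\alpha s\bigr)
\]
over the compact set $\Ccal(V)$. We must show that $\Theta^*\ge\Theta_V(\alpha)$.

\medskip\noindent\emph{Step 1: an extremal line.}
Let $h_0$ attain the minimum, and put
\[
\psi(s,t)=h_0(s\one+t\bl)-\alpha s-\Theta^*t-\min_{s'\in I}\bigl(h_0(s'\one)-\alpha s'\bigr).
\]
Applying the definition of $\Theta^*$ to translates and rescalings of $h_0$, we get
\begin{equation}\label{eq:dpp}
\psi(s,t)\ge\min_{s'\in s+\tau I}\psi(s',t-\tau)\qquad\text{for }0<\tau\le t.
\end{equation}
Hence $\psi\ge0$ on the triangle $\Delta=\{0\le t\le1,\ s\in(1-t)I\}$, and $\psi(0,1)=0$. Starting at $(0,1)$ and using~\eqref{eq:dpp} repeatedly with $\tau=1/k$, we find a chain of zeros of $\psi$ in $\Delta$. Letting $k\to\infty$ gives a Lipschitz path $(s(t),t)$ of zeros in $\Delta$, with $-s'(t)\in I$ wherever the derivative exists. Fix such a time $t_1\in(0,1)$, and put
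\[
c=-s'(t_1),\qquad b=\bl-c\one,\qquad\kappa=\Theta^*-c\alpha.
\]
Our goal becomes
\begin{equation}\label{eq:goal}
\kappa\ge\Theta_V(\alpha)-c\alpha.
\end{equation}

Let $J=\{\tau(s-c):\tau\ge0,\ s\in I\}$. Let $\mathcal X$ be the set of functions $h$ such that, for all $y\in\R$ and $\sigma\in J$,
\begin{equation}\label{eq:contact}
T_{yb}h\in\Ccal(V),\qquad h(yb)=\kappa y,\qquad h(yb+\sigma\one)\ge\kappa y+\alpha\sigma.
\end{equation}
Put $p(t)=s(t)\one+t\bl$. Any limit of $r^{-1}(T_{p(t_1)}h_0)(r\,\cdot)$ as $r\to0$ lies in $\mathcal X$. Indeed, the first condition holds because $t_1>0$, and the second because $p'(t_1)=b$ and $\psi$ vanishes on the path. For the third, let $\sigma=\tau(s-c)$. For small $r$, the point
\[
p(t_1+r(y+\tau))-r\tau(\bl-s\one)=p(t_1)+r(yb+\sigma\one)+o(r)
\]
comes from $\Delta$, where $\psi\ge0$.

\medskip\noindent\emph{Step 2: averaging.}
The set $\mathcal X$ is compact and nonempty. The translations $T_{yb}$ and the rescalings define a continuous action on it of the group of increasing affine maps of the line. This group is solvable, so it preserves a probability measure $\mathbf P$ on $\mathcal X$. The average $\bar h=\int h\,d\mathbf P(h)$ is submodular, homogeneous of degree one, and satisfies $\bar h(v+yb)=\bar h(v)+\kappa y$.

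Let $H_{\lambda\lambda'}=\partial_\lambda\partial_{\lambda'}\bar h$ in the sense of distributions. By submodularity, this is a nonpositive measure when $\lambda\ne\lambda'$. The two symmetries give
\[
\sum_{\lambda'}v_{\lambda'}H_{\lambda\lambda'}=0,\qquad\sum_{\lambda'}b_{\lambda'}H_{\lambda\lambda'}=0.
\]
Expanding the square, we deduce that on the open positive orthant and on the open negative orthant,
\[
\sum_{\lambda\ne\lambda'}v_\lambda v_{\lambda'}\Bigl(\frac{b_\lambda}{v_\lambda}-\frac{b_{\lambda'}}{v_{\lambda'}}\Bigr)^2H_{\lambda\lambda'}=0.
\]
All terms have the same sign. Therefore, in these two orthants,
\begin{equation}\label{eq:vanish}
H_{\lambda\lambda'}=0\quad\text{where}\quad b_\lambda/v_\lambda\ne b_{\lambda'}/v_{\lambda'}.
\end{equation}
The measure $\partial_\lambda\partial_{\lambda'}h$ is nonpositive for every $h\in\mathcal X$. So on an open set where $H_{\lambda\lambda'}$ vanishes, it vanishes for $\mathbf P$-almost every $h$.

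If $\lambda>c\ge\lambda'$, then~\eqref{eq:vanish} applies to the whole positive orthant. Thus almost every $h$ splits at $c$. Suppose that one such $h$ is not confined at $c$. Since $yb-\bl+s\one=(y-1)b+(s-c)\one$, Lemma~\ref{lem:key} and~\eqref{eq:contact} give
\[
\kappa y\ge\kappa(y-1)-c\alpha+\Theta_V(\alpha),
\]
which is~\eqref{eq:goal}. We may therefore assume that almost every $h$ splits and is confined at $c$.

\medskip\noindent\emph{Step 3: the case $\alpha>\dim M$.}
Here $M\ne V$, so $c<\lmax$ and $J\supset[0,\infty)$. Put $\alpha'=\alpha-\dim M$. For almost every $h$ and all $\sigma\ge0$,
\[
h(\sigma\one_+)=h(\sigma\one)-h(\sigma\one_-)\ge\alpha'\sigma.
\]
In particular $\alpha'\le\dim V_+$. Take $R$ large. By splitting and Lemma~\ref{lem:profiles}(3), there is $h'\in\Ccal(V_+)$ with $h'(v)=h(v_+)$ whenever $v_+\ge0$ and $\|v\|\le R$. As $c\ge\lmin$, the induction hypothesis applies to $V_+$. Applied to $T_{-c\one}h'$, it gives
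\[
h(b_+)\ge\Theta_{V_+}(\alpha')-c\alpha'.
\]
Confinement gives $h(-b_-)\le c\dim M-\tr M$. Averaging both bounds, we obtain
\[
\kappa=\bar h(b_+)-\bar h(-b_-)\ge\tr M+\Theta_{V_+}(\alpha')-c\alpha.
\]
Now~\eqref{eq:goal} follows from Lemma~\ref{lem:Theta}(2) for $M\subset M\oplus V_+$.

\medskip\noindent\emph{Step 4: the case $\alpha\le\dim M$.}
If $c=\lmin$, then $\kappa=h(b)\ge0$ by monotonicity, and~\eqref{eq:goal} follows from Lemma~\ref{lem:Theta}(3). So let $c>\lmin$, in which case $J\supset(-\infty,0]$.

Let $O_0$ be the set of $v$ in the open negative orthant for which $b_\lambda/v_\lambda$ is strictly decreasing in $\lambda$. It is an open convex cone containing $-\one$. By~\eqref{eq:vanish} and invariance along $b$, all mixed derivatives of $\bar h$ vanish on the convex set $O=O_0+\R b$. Choose $h\in\mathcal X$ with the same property. Then $h(v)=\sum f_\lambda(v_\lambda)$ on $O$, where the $f_\lambda$ are Lipschitz, and $f_\lambda$ is defined on all of $\R$ if $b_\lambda\neq0$.

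Choose $y$ so that $yb_\lambda$ is a Lebesgue point of $f'_\lambda$ whenever $b_\lambda\ne0$. The line $\R b$ lies in the closure of $O$, so~\eqref{eq:contact} gives
\[
\sum_{b_\lambda\ne0}b_\lambda f_\lambda'(yb_\lambda)=\kappa,\qquad
\frac1r\int_0^r\sum_\lambda f'_\lambda(yb_\lambda-\sigma)\,d\sigma\le\alpha\quad(r>0).
\]
By the Lebesgue point property, we can choose $\sigma_i\downarrow0$ so that $h$ is differentiable at $yb-\sigma_i\one$, and its gradients there converge to a vector $d$ with
\[
d\cdot b=\kappa,\qquad|d|\le\alpha.
\]
By Lemma~\ref{lem:profiles}(2), the differentials of $h$ at these points belong to $\Ccal(V)$, and so does their limit. Lemmas~\ref{lem:linear} and~\ref{lem:Theta}(3) now give
\[
\kappa=d\cdot\bl-c|d|\ge\Theta_V(|d|)-c|d|\ge\Theta_V(\alpha)-c\alpha.\qedhere
\]
\end{proof}

\section{Proof of Lemma~\ref{lem:key}}\label{sec:key}

We will use the Remez inequality in several variables~\cite{BG}. If $f\ne0$ is a polynomial map of degree at most $q$ on a cube, then the set where $\|f\|\le\rho\sup\|f\|$ has relative measure $O(\rho^{1/q})$, with a constant depending only on $q$ and the dimensions. In particular, $\|f\|\approx\sup\|f\|$ typically.

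Throughout this section, $h$ splits and is not confined at $c$. We first show that $h$ is the profile of a superposition of curves.

\begin{lemma}\label{lem:curves}
There is a system with profile $h$ of the following form. Its measure $\nu$ is the law of $\gamma(\theta)$, where $\theta$ is uniform in $[-1,1]$ and $\gamma$ is an independent random polynomial curve of bounded degree, with $\gamma'$ bounded and taking values in $V_+$. Its set $E'$ consists of triples $(\gamma,\theta,u)$ with $\sup\|\gamma'\|\gtrapprox e^{-AN}$, for a constant $A$.
\end{lemma}

\begin{proof}
Start with any system $(\mu,E)$ with profile $h$, and let $\delta=e^{-RN}$. For a pair $(x,u)$, let $D$ be the cube of the unit grid containing $x$, and put
\begin{align*}
P&=\{x'\in D:(ux')_+\text{ and }(ux)_+\text{ lie in the same $\delta$-cube of }V_+\},\\
Q&=\{x'\in D:x'_-\text{ and }x_-\text{ lie in the same $\delta$-cube of }V_-\}.
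\end{align*}
Note that $Q$ does not depend on $u$, and that $(ux)_-$ depends only on $u$ and $x_-$. By Lemma~\ref{lem:markov}, the masses of $D,P,Q$, and $P\cap Q$ are $\approx\mu(x+u^{-1}B_v)$ for $v=0,R\one_+,R\one_-$, and $R\one$, respectively. Since $h$ splits,
\begin{equation}\label{eq:product}
\frac{\mu(P\cap Q)}{\mu(P)}\approx\frac{\mu(Q)}{\mu(D)}\qquad\text{on }E.
\end{equation}
This holds for each $R$, hence also if $R\to\infty$ slowly enough with $N$. We make this choice, so that $\delta$ is negligible.

\medskip\noindent\emph{Construction of the curves.}
Let $E_u$ and $E_x$ denote the sections of $E$. Choose $(x,u)$ according to $\mu\times m$ conditioned on $E$. Then choose $x_0$ according to $\mu$ conditioned on $E_u\cap P$, and independently choose $u'$ according to $m$ conditioned on $E_x$. With probability $1-o(1)$, we have $\mu(E_u\cap P)\approx\mu(P)$ and $m(E_x)\approx1$. We condition on this event. The law of $(x_0,x,u,u')$ is then
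\[
\lessapprox\frac{1_P(x_0)\,1_E(x,u)}{\mu(P)}\,d\mu(x_0)\,d\mu(x)\,dm(u)\,dm(u').
\]
Let $\omega$ be the law of a pair $(x_0,Q)$, where $x_0$ has law $\mu$, and $Q$ is chosen inside the unit cube $D$ of $x_0$ with probability $\mu(Q)/\mu(D)$. Integrating over $x\in P\cap Q$ and using~\eqref{eq:product}, we find that
\begin{equation}\label{eq:indep}
\text{the law of }(x_0,Q,u,u')\text{ is }\lessapprox\omega\times m\times m.
\end{equation}

Let $w\in V_-$ be the center of the $\delta$-cube defining $Q$, minus $(x_0)_-$. Then $\|w\|\ll1$. Define a polynomial map $\Gamma:\Omega\to V$, depending only on $(x_0,Q)$, by
\[
\Gamma(g)=x_0+g^{-1}(gw)_-=x_0+w-g^{-1}(gw)_+.
\]
Its derivatives are bounded and lie in $V_+$. Since $x_0\in P$ and $x\in Q$, we have $u(x-x_0)=(uw)_-+O(\delta)$. That is,
\begin{equation}\label{eq:oncurve}
x=\Gamma(u)+O(\delta).
\end{equation}

\medskip\noindent\emph{The maps $\Gamma$ are far from constant.}
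As $h$ is not confined, there is $v=v_-\ge0$ with $h(v)>\sum v_\lambda\dim M_\lambda$. Put $A=\|v\|$. We claim that the event $\sup\|\nabla\Gamma\|\le e^{-AN}$ has exponentially small probability.

Let $\mathcal L$ send $w'\in V$ to the polynomial $g\mapsto(gw')_+$. If $w'\in V_\lambda$, the $V_{\lambda'}$-component of $\mathcal Lw'$ is homogeneous of weighted degree $\lambda'-\lambda$. So the $V_\lambda$ are mapped into fixed, linearly independent spaces of polynomials. As $N\to\infty$, the map $\mathcal L$ converges to a map with kernel $M$. Taking singular value decompositions on each $V_\lambda$, we find graded subspaces $M'$, depending on $N$, such that
\[
\dim M'_\lambda=\dim M_\lambda,\qquad\operatorname{dist}(w',M')\ll\|\mathcal Lw'\|\quad\text{for all }w'\in V.
\]

On the event in question, $(gw)_+=O(e^{-AN})$ for $g\in\Omega$, and hence for $g$ in any fixed bounded set. Thus $u(x-x_0)=uw+O(e^{-AN})$ and $\|\mathcal L(uw)\|\ll e^{-AN}$. So $u(x-x_0)$ lies within $O(e^{-AN})$ of a bounded part of $M'$. Given $(x_0,u)$, this restricts $x$ to $O(e^{N\sum v_\lambda\dim M_\lambda})$ translates of $u^{-1}B_v$.

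Consider the sets $Q\subset D$ containing a point of $E_u$ in one such translate. They all lie in $x'+O(1)u^{-1}B_v$, for a single $x'\in E_u\cap D$. Their total mass is therefore $\lessapprox e^{-Nh(v)}\mu(D)$. The claim now follows from~\eqref{eq:indep} and the choice of $v$.

By the claim, the Remez inequality, and~\eqref{eq:indep}, we may condition on an event of probability $\gg1$ on which $\|\partial_i\Gamma(u)\|\gtrapprox e^{-AN}$ for a fixed index $i$. Let $\theta$ be the $i$-th coordinate of $u$, and let $\gamma$ be the restriction of $\Gamma$ to the $i$-th coordinate line through $u$. Under $\omega\times m$, the curve $\gamma$ has a law $\omega'$ and is independent of $\theta$. We define $\nu$ as the law of $\gamma(\theta)$ under $\omega'\times\Leb$, with $\Leb$ normalized. By~\eqref{eq:indep}, the actual law of $(\gamma,\theta,u')$ is $\lessapprox\omega'\times\Leb\times m$.

\medskip\noindent\emph{The profile of $\nu$.}
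Write the actual laws of $(x,u')$ and $(\gamma(\theta),u')$ as $\mu_{u'}\,dm(u')$ and $\nu_{u'}\,dm(u')$. Then $\mu_{u'}\lessapprox\mu$ and $\nu_{u'}\lessapprox\nu$. Fix any $v\in\R^\Sigma$, and put $B=u'^{-1}B_v$. By~\eqref{eq:oncurve} and Lemma~\ref{lem:markov}, typically
\[
\nu(\gamma(\theta)+B)\gtrapprox\nu_{u'}(\gamma(\theta)+B)\ge\mu_{u'}(x+\tfrac12B)\gtrapprox\mu(x+\tfrac12B).
\]
In the same way, $\mu(x+2B)\gtrapprox\nu(\gamma(\theta)+B)$. Since $(x,u')\in E$, the measure $\nu$ satisfies~\eqref{eq:profile} at $(\gamma(\theta),u')$ on a set $E'$ of triples with actual probability $1-o(1)$. This set has measure $\approx1$ for $\omega'\times\Leb\times m$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:key}]
We use the system of Lemma~\ref{lem:curves}.

\medskip\noindent\emph{Step 1: a fixed direction.}
After refining, there are $A_\lambda\in[0,\infty]$ such that, uniformly on $E'$,
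\[
-\frac1N\log\sup_{\theta'\in[-1,1],\,g\in\Omega}\|(g\gamma'(\theta'))_\lambda\|\longrightarrow A_\lambda.
\]
Some $A_\lambda$ is finite. Let $\ell$ be the largest weight with this property. Then $\ell>c$, because $\gamma'\in V_+$. By the Remez inequality, $\|(u\gamma'(\theta))_\ell\|\approx e^{-NA_\ell}$ on $E'$. Put
\[
\mathcal K=\{yb+s\one-t\bl:|s|\le\|\bl\|,\ 0\le t\le1\}.
\]
We take $y\ge2$ so large that, for all $p\in\mathcal K$,
\begin{equation}\label{eq:dominate}
p_\ell-A_\ell\ge3,\qquad p_\ell-A_\ell\ge p_\lambda+3\quad\text{for }\lambda<\ell.
\end{equation}

Now fix $0<\vare<\min(1,\min_j\beta_j)$. As in the proof of Lemma~\ref{lem:profiles}(2), choose a right translate $\Omega'$ of $\Omega_1$ over which $E'$ has density $\approx1$, and restrict $u$ to it. Its diameter is $O(e^{-\vare N})$. Cut each curve into arcs with parameter length $\asymp e^{-\vare N}$, and keep the arcs which occur in $E'$. On the product of such an arc with $\Omega'$, the polynomial $(u\gamma'(\theta))_\ell$ is constant up to a relative error $\lessapprox e^{-\vare N}$.

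Sort the arcs into $O(e^{n\vare N})$ classes, according to the direction of this vector up to $e^{-\vare N}$. Let $\tilde\nu\le\nu$ be the part of $\nu$ coming from the class of the arc containing our point $x=\gamma(\theta)$. Summing the inequality of Lemma~\ref{lem:markov} over the classes, we see that typically
\[
\nu(x+u^{-1}B_v)\lessapprox e^{n\vare N}\tilde\nu(x+u^{-1}B_v).
\]
Fix a class in which $E'$ has density $\approx1$, and refine as in Lemma~\ref{lem:profiles}. We obtain a function $\tilde h$ with
\begin{equation}\label{eq:htilde}
\tilde\nu(x+u^{-1}B_v)\approx e^{-N\tilde h(v)}\nu(x+u^{-1}B_0),\qquad h\le\tilde h\le h+n\vare.
\end{equation}

Let $z\in V_\ell$ be the unit vector along $(u\gamma'(\theta))_\ell$, for one triple of $E'$ in this class. By the choice of $\ell$, the polynomial $g\mapsto(g\gamma'(\theta))_{\ell+\beta_j}$ has negligible coefficients. Differentiating it along $g=\exp(\sigma X_j)u$ shows that $X_jz$ is negligible. We replace each $X_j$ by its composition with the orthogonal projection to $z^\perp$. This negligible change does not affect~\eqref{eq:htilde}, and now $X_jz=0$.

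Along a subsequence, $z$ converges to a vector $z_\infty\in V_\ell$ spanning a submodule of $V$. Put $V'=V/\R z_\infty$. It is nonzero, since $V_-\ne0$. Identifying $V/\R z$ with $V'$ by graded rotations tending to the identity, we get module structures converging to that of $V'$.

\medskip\noindent\emph{Step 2: passing to the quotient.}
Put $r=\vare/10$. We claim that for each $p\in\mathcal K$ there is $h'\in\Ccal(V')$ with
\begin{equation}\label{eq:quotient}
T_p\tilde h(v)=v_\ell+h'(v)\qquad\text{for }\|v\|\le r.
\end{equation}

The coefficient of $\bl$ in $p$ is at least $1$. The proof of Lemma~\ref{lem:profiles}(2), applied inside $\Omega'$, therefore gives a system $(\mu,E)$ with profile $T_p\tilde h$. Here $\mu$ is a multiple of $(g_pu_0)_*\tilde\nu$, for some $u_0\in\Omega'$.

On any of our arcs, the tangent vector $g_pu_0\gamma'$ has $\ell$-component of size $\approx e^{N(p_\ell-A_\ell)}$. Its components of weight $\lambda<\ell$ are $O(e^{Np_\lambda})$, and those of higher weight are negligible. By~\eqref{eq:dominate}, $\mu$ is a superposition of arcs of length at least $e^N$, whose unit tangents are within $e^{-\vare N/2}$ of $z$. Each arc carries a measure comparable to a multiple of its length.

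Let $B=u^{-1}B_v$ with $\|v\|\le r$, and let $Y=[-e^{rN},e^{rN}]z$. The body $B$ lies between balls of radii $\asymp e^{-rN}$ and $\asymp e^{rN}$. It meets $\R z$ in a segment of length $2e^{-Nv_\ell}$, since $uz=z$. A subarc of length $O(e^{rN})$ stays within $O(e^{-4rN})$ of a line parallel to $z$. So an arc which meets $x+B$ does so in length $\ll e^{-Nv_\ell}$, and it meets $x+2B+Y$ in length $\gg e^{rN}$. This gives
\[
e^{N(v_\ell+r)}\mu(x+B)\ll\mu(x+2B+Y).
\]
On the other hand, $2B+Y$ is covered by $O(e^{N(v_\ell+r)})$ translates of $\frac12B$. By Lemma~\ref{lem:markov}(a), typically
\[
\mu(x+B+Y)\approx\mu(x+2B+Y)\approx e^{N(v_\ell+r)}\mu(x+B).
\]

Let $Z$ be the cube containing $x$ in a grid of side $e^{rN}$. The set $Z\cap(x+B+\R z)$ contains $Z\cap(x+B+Y)$, and lies in $x+B+O(1)Y$. By Lemma~\ref{lem:markov}, typically
\[
\mu\bigl(Z\cap(x+B+\R z)\bigr)\approx e^{N(v_\ell+r)}\mu(x+B).
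\]
Choose a cube $Z$ over which $E$ has density $\approx1$, push the normalized measure $\mu|_Z$ to $V/\R z$, and refine. The resulting profile $h'$ satisfies~\eqref{eq:quotient}.

\medskip\noindent\emph{Step 3: iteration.}
Every $h'\in\Ccal(V')$ satisfies
\begin{equation}\label{eq:induct}
\ell+h'(\bl)\ge\min_{s\in I}\bigl(h'(s\one)-(\alpha-1)s\bigr)+\Theta_V(\alpha),
\end{equation}
where $I$ is still the interval of $V$. For $\alpha\ge1$, this follows from the induction hypothesis and Lemma~\ref{lem:Theta}(2). For $\alpha<1$, take $s=\lmin$, and use $h'(\bl)\ge h'(\lmin\one)$ together with
\[
\ell+(\alpha-1)\lmin\ge\alpha\ell\ge\Theta_V(\alpha).
\]

Let $\tau=1/k$ be so small that $\tau\|\bl\|\le r$. Applying~\eqref{eq:induct} to a rescaling of the profile $h'$ in~\eqref{eq:quotient}, we get
\[
\tilde h(p+\tau\bl)\ge\min_{s\in I}\bigl(\tilde h(p+\tau s\one)-\alpha\tau s\bigr)+\tau\Theta_V(\alpha)\qquad\text{for all }p\in\mathcal K.
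\]
We use this $k$ times, beginning with $p+\tau\bl=yb$. All the points $p$ which arise lie in $\mathcal K$, and the result is
\[
\tilde h(yb)\ge\min_{s\in I}\bigl(\tilde h(yb-\bl+s\one)-\alpha s\bigr)+\Theta_V(\alpha).
\]
By~\eqref{eq:htilde}, the same holds for $h$ with a loss of $n\vare$. Since $y$ was chosen before $\vare$, we may let $\vare\to0$.
\end{proof}

\section{Proofs of Corollary~\ref{cor:semisimple} and Theorem~\ref{thm:proj}}

\begin{proof}[Proof of Corollary~\ref{cor:semisimple}]
Let $W$ be a submodule. A generator $w$ of its top exterior power is a $U$-fixed vector of weight $\tr W$ in a representation of $H$. It is a standard fact that this weight is nonnegative, and vanishes only if $H$ fixes $w$. We recall the argument.

Write $a_t=\exp(ta)$, and choose a maximal split torus containing it. Each component of $w$ under this torus is $U$-fixed. By the representation theory of $\mathfrak{sl}_2$, its weight $\chi$ satisfies $\langle\chi,\sigma\rangle\ge0$ for every restricted root $\sigma$ with $\sigma(a)>0$. With the scalar product induced by the Killing form,
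\[
\chi(a)=2\sum_{\sigma(a)>0}\sigma(a)\langle\chi,\sigma\rangle\dim\mathfrak h_\sigma\ge0.
\]
If equality holds, the component is killed by the root spaces $\mathfrak h_{\pm\sigma}$ for all these $\sigma$, and they generate $\mathrm{Lie}(H)$.

Thus $\tr W\ge0$, with equality exactly when $W$ is $H$-invariant. This proves that $\Theta_V\ge0$, and settles the case of integral $\alpha$. If $\Theta_V$ vanished at a nonintegral $\alpha$, there would be $H$-invariant subspaces $W\subset W'$ with $\dim W'/W=1$. By complete reducibility, $V$ would have a nonzero fixed vector.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:proj}]
Clearly (3) implies (1). For a submodule $W$ we have $\pi_u(W)=W\cap V_+$, so (1) implies (2).

Assume (2), so that $\Theta_V(k)=\tr V_+$. Increasing $c$ slightly, we may assume it is not a weight. Only the lower bound in (3) needs proof. Let $0<\alpha'<\alpha<\min(\dim F,k)$. By Frostman's lemma, there is a probability measure $\mu$ on a compact subset of $F$ with $\mu(B(x,r))\ll r^\alpha$.

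For a small dyadic $\rho$, let $\mu_\rho$ be the convolution of $\mu$ with the uniform measure on $B(0,\rho)$. Then
\[
\mu_\rho(B(x,r))\ll\rho^{\alpha-k}r^k\qquad\text{for all }r>0.
\]
Fix $q$ with $q|\lambda-c|\ge1$ for all weights $\lambda$, and put $t=q\log(1/\rho)$. The ellipsoid $\mathsf B=e^{ct}a_{-t}B(0,1)$ has semiaxes at most $\rho$ along $V_+$, and at least $1/\rho$ along $V_-$. Its section $\mathsf B_+=\mathsf B\cap V_+$ has volume $|\mathsf B_+|\asymp e^{(ck-\tr V_+)t}$.

Apply Theorem~\ref{thm:main} to $\mu_\rho$, with exponent $k$, with $\delta=e^{ct}$, and with $\vare$ so small that $\alpha-q\vare>\alpha'$. For $u$ outside a set of measure $\rho^{q\eta}$, and for $x\in F_u$, we get
\[
\mu_\rho(x+u^{-1}\mathsf B)\ll\rho^{\alpha-k-q\vare}|\mathsf B_+|.
\]
Since $\mu_\rho$ has bounded support, the same bound holds for the $(\pi_u)_*(\mu_\rho|_{F_u})$-mass of every translate of $\frac14\mathsf B_+$. By covering, this measure gives mass $\ll\rho^{\alpha-q\vare}$ to each ball of radius $O(\rho)$. Consequently, if $Y\subset V_+$ is a union of at most $\rho^{-\alpha'}$ balls of radius $\rho$, then
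\begin{equation}\label{eq:cover}
\mu(\pi_u^{-1}Y)\ll\rho^{\alpha-q\vare-\alpha'}+\rho^{q\eta}.
\end{equation}

By the Borel--Cantelli lemma, almost every $u$ satisfies~\eqref{eq:cover} for all small dyadic $\rho$. Suppose that $\dim\pi_u(F)<\alpha'$ for such a $u$. Then $\pi_u(F)$ has a cover by balls with arbitrarily small dyadic radii, at most $\rho^{-\alpha'}$ of which have radius $\rho$. Summing~\eqref{eq:cover} over $\rho$ gives $\mu(F)<1$, a contradiction. Letting $\alpha'$ increase to $\min(\dim F,k)$, and exhausting $U$ by bounded open sets, we obtain (3).
\end{proof}

\end{document}
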